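\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}

\title{Brownian Motion from the Lorentz Gas with\\ Untruncated Inverse Power Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random Lorentz gas is a basic model for deriving diffusion from Newton's law. Derivations for scatterers of finite range use the independence of the unexplored medium from the past of the particle. This independence is lost for an inverse power potential, where every scatterer acts at all times and its influence is amplified exponentially. In this paper, we consider Poisson scatterers in three dimensions with the untruncated potential $(\eps/|x|)^s$, $s>2$. We prove that, for a typical configuration, the law of the trajectory stays polynomially close to that of the linear Boltzmann process without angular cutoff during polynomially many mean free times. On these time scales the particle therefore converges to Brownian motion, with an explicit diffusion coefficient. The main tool is a screening property of the Poisson process: the field of an added scatterer can be cancelled to exponential accuracy by displacing the others, with almost no change in their law.
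\end{abstract}

\section{Introduction}

A central task of kinetic theory is to explain how diffusion arises from reversible mechanics. We study this question for a particle governed by
\begin{equation}\label{newton}
\dot X_t=V_t,\qquad \dot V_t=F_\omega(X_t):=\sum_{y\in\omega}F(X_t-y),
\end{equation}
where $\omega$ is a Poisson process of unit intensity on $\R^3$ and
\[
F=-\nabla U,\qquad U(x)=(\eps/|x|)^s,\qquad s>2 .
\]
These are exactly the exponents for which the series in \eqref{newton} converges absolutely. They include Maxwell's case $s=4$. The mean distance between large deflections is of order $\eps^{-2}$, and $\eps\to0$ is the Boltzmann--Grad limit.

For scatterers of finite range, convergence to the linear Boltzmann equation goes back to \cite{Gallavotti,Spohn,BBS}. Lutsko and T\'oth \cite{LT} proved convergence to Brownian motion for hard spheres in three dimensions, over a number of mean free times that is a power of the small parameter. Related diffusive limits are known for the planar Lorentz gas \cite{BNPP}, for weak and rapidly mixing random potentials \cite{KR}, and for a tagged particle in a hard-sphere gas \cite{BGSR}.

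For long-range forces, Desvillettes and Pulvirenti \cite{DP} obtained the planar linear Boltzmann equation without angular cutoff from inverse power potentials truncated at a macroscopically vanishing distance. Ayi \cite{Ayi} and Egginton and Theil \cite{ET} treated a tagged particle in a gas, with potentials of infinite range that decay faster than exponentially. Nota, Simonella and Vel\'azquez \cite{NSV} constructed the random fields generated by untruncated power laws and identified the expected kinetic equations, without proving convergence of the dynamics. These works concern a bounded number of mean free times. We address the problem of deriving Brownian motion on polynomial time scales, as in \cite{LT}, for the untruncated system \eqref{newton}. We are not aware of an earlier result of this kind.

The obstacle is instability. The linearized flow can grow like the exponential of a negative power of $\eps$, while the force decays only algebraically. Removing one distant scatterer can thus change the whole trajectory. A pathwise comparison with a truncated model is unavailable, and the position of the next scatterer is not independent of the path that leads to it.

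We do not remove that scatterer alone. We also displace the others, so that the two configurations have the same polynomial moments up to a high order. The difference of their fields then decays exponentially in space, and this decay dominates the growth of errors in time; see Theorem \ref{screening}. From this we obtain a comparison with the Boltzmann process whose error grows only polynomially in time, and then the Brownian limit; see Theorems \ref{main} and \ref{brownian}. The proof also uses multipole expansions \cite{GR}, changes of variables on Poisson space in the spirit of Bismut \cite{Bismut}, the perturbed test function method \cite{PSV}, and Lindeberg's replacement argument.

Section \ref{model} introduces the scaling and the limiting process. Section \ref{results} states the results, and Section \ref{proofs} contains their proofs. Section \ref{conclusion} discusses what remains open.

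\section{The Lorentz Gas and Its Kinetic Approximation}\label{model}

We measure space and time in mean free paths by setting
\[
\X(t)=\eps^2X_{\eps^{-2}t}.
\]
The initial state $z=(\X(0),V_0)$ is random and independent of $\omega$. Its density $f_0$ may depend on $\eps$, subject to the following condition.

\begin{assumption}\label{data}
The probability density $f_0(x,v)$ vanishes unless $1\le|v|\le2$. Moreover, $f_0(x,v)\le\bar f(x)$ for a function $\bar f$ with $\|\bar f\|_{L^1}+\|\bar f\|_{L^\infty}\le C_0$.
\end{assumption}

Throughout, $A\lesssim B$ means $A\le CB$ with $C$ depending only on $s$ and $C_0$, and $\eps$ is small in terms of these two numbers.

Let $\theta(b)$ be the deflection angle for the potential $|x|^{-s}$ at unit speed and impact parameter $b$. We use the following classical facts; see \cite[Chapter II]{Cercignani}. The function $\theta$ is $C^1$ on $[0,\infty)$ and decreases from $\pi$ to $0$, with
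\begin{equation}\label{angle}
\pi-\theta(b)\asymp b\quad(b\to0),\qquad
\theta(b)\asymp b|\theta'(b)|\asymp b^{-s}\quad(b\to\infty).
\end{equation}
An incoming velocity $v$ and an impact vector $\beta\perp v$ produce the outgoing velocity
\[
S(v,\beta)=v\cos\theta+|v|\frac{\beta}{|\beta|}\sin\theta,\qquad \theta=\theta(|v|^{2/s}|\beta|).
\]
For speeds in a fixed compact subset of $(0,\infty)$, \eqref{angle} gives
\begin{equation}\label{Slip}
|S(v,\beta)-S(v',\beta')|\lesssim |v-v'|+\frac{|\beta-\beta'|}{1+|\beta|}.
\end{equation}

The \emph{linear Boltzmann process} $(Y,W)$ is defined by $\dot Y=W$, where $W$ is the jump process with generator
\begin{equation}\label{generator}
\cL\varphi(v)=|v|\int_{v^\perp}\big[\varphi(S(v,\beta))-\varphi(v)\big]\,d\beta .
\end{equation}
We write $P_t$ for the semigroup of $W$. The process preserves speed, its law is covariant under rotations, and multiplying the speed by $\lambda$ multiplies all jump rates by $\lambda^{1-4/s}$. It has infinitely many jumps in every interval. Since $s>2$, their angles have finite expected sum, and \eqref{generator} converges absolutely for Lipschitz $\varphi$.

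\section{Convergence on Polynomially Long Time Intervals}\label{results}

Our first result compares the two laws on path space for a typical fixed configuration of scatterers. We write $\X^{\omega,z}$ and $Y^z$ to display the configuration and the initial state.

\begin{theorem}\label{main}
For every $s>2$ there is $a>0$ with the following property. Suppose that $f_0$ satisfies Assumption \ref{data}, that $\eps$ is small, and that $1\le T\le\eps^{-a}$. If $G:C([0,T];\R^3)\to[-1,1]$ is $1$-Lipschitz for the uniform norm, then
\[
\E_\omega\left|\int\big[G(\X^{\omega,z})-\E\,G(Y^z)\big]f_0(z)\,dz\right|\le\eps^a .
\]
\end{theorem}

The uniformity in $T$ allows a diffusive rescaling. Set
\[
A_s=2\pi\int_0^\infty(1-\cos\theta(b))\,b\,db,\qquad D(w)=\frac{w^{1+4/s}}{3A_s}.
\]

\begin{theorem}\label{brownian}
Let $s>2$, and let $T=T_\eps\to\infty$ with $T\le\eps^{-a}$. Let $f_0(x,v)=T^{-3/2}g_0(T^{-1/2}x,v)$, where $g_0$ is a fixed density satisfying Assumption \ref{data}. Then the conditional law, given $\omega$, of
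\[
\big(T^{-1/2}\X(Tt)\big)_{0\le t\le1}
\]
converges weakly, in probability, to the law of $\big(x+\sqrt{2D(|v|)}\,\mathbf B_t\big)_{0\le t\le1}$. Here $(x,v)$ has density $g_0$, and $\mathbf B$ is an independent standard Brownian motion in $\R^3$.
\end{theorem}

Evaluation at a single time gives the heat equation on each energy shell.

\begin{corollary}
In the setting of Theorem \ref{brownian}, for $0\le t\le1$, the conditional law of $T^{-1/2}\X(Tt)$ converges weakly, in probability, to the measure with density $\int g(t,x,v)\,dv$, where $\partial_tg=D(|v|)\Delta_xg$ and $g(0)=g_0$.
\end{corollary}

Theorem \ref{main} rests on a statement that involves no dynamics. Put $\ell=\eps^{-1/50}$. We call two configurations $\omega^+,\omega^-$ a \emph{screened pair} if they have the following properties.
\begin{itemize}
\item[(a)] After deleting from each at most $\ell^3$ points, all in $B(0,\ell)$, the remaining points can be matched bijectively with displacements at most $\eps^{20}$.
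\item[(b)] If $|x|\ge\ell$ and $x$ is at distance at least $\eps^2$ from one of the two configurations, then
\begin{equation}\label{decay}
|F_{\omega^+}(x)-F_{\omega^-}(x)|\le\eps^{20}\exp\big(-\eps^{2/5}\min\{|x|,\eps^{-2}\}\big).
\end{equation}
\end{itemize}

\begin{theorem}\label{screening}
For small $\eps$ there is a coupling of two Poisson processes $\omega^0$ and $\omega^-$ of unit intensity such that $\omega^+=\omega^0\cup\{0\}$ and $\omega^-$ form a screened pair with probability at least $1-\eps^{1/400}$.
\end{theorem}

\begin{remark}
Along a typical trajectory, errors grow at an average exponential rate $O(\eps^{1/2})$; see \eqref{means}. This is smaller than the rate $\eps^{2/5}$ in \eqref{decay}. A particle that approaches the origin for the first time therefore follows almost the same path in $\omega^+$ and $\omega^-$. This property takes the place of finite range.
\end{remark}

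\section{Technical proofs of the main theorems}\label{proofs}

We prove Theorem \ref{screening} first, since the other results depend on it.

\subsection{Proof of Theorem \ref{screening}}

Set $\iota=\eps^{1/200}$. Let $n\ge1$ and $\lambda\ge\iota^{-1}$ satisfy $n\lambda\le\eps^{-2}$. With $\sigma=\lambda\sqrt n$, consider the normalized Hermite polynomials
\[
p_\alpha(y)=\prod_{i=1}^3\frac{\mathrm{He}_{\alpha_i}(y_i/\sigma)}{\sqrt{\alpha_i!}},\qquad 1\le|\alpha|\le n .
\]
The relations $\mathrm{He}_k'=k\,\mathrm{He}_{k-1}$ and $|\mathrm{He}_k(0)|\le\sqrt{k!}$ give
\begin{equation}\label{taylor}
|\partial^\mu p_\alpha(0)|\le\lambda^{-|\mu|}\quad\text{for all multi-indices }\mu .
\end{equation}
The next lemma changes these moments of a Poisson sample by a prescribed small amount.

\begin{lemma}\label{moments}
There is an absolute constant $C_*$ with the following property. Put $Q=B(0,C_*n\lambda)$ and $L=(n|\log\eps|)^{C_*}$. For every vector $h=(h_\alpha)$ there is a coupling of two Poisson processes $\pi,\pi'$ of intensity $1/6$ such that, with probability at least $1-L|h|-\eps$:
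\begin{itemize}
\item[(i)] they agree outside $Q$, and $\pi$ has at most $|Q|$ points $y_i$ in $Q$;
\item[(ii)] the points of $\pi'$ in $Q$ can be labelled $y_i'$ so that $|y_i'-y_i|\le L|h|$ and
\[
\sum_i\big[p_\alpha(y_i')-p_\alpha(y_i)\big]=h_\alpha,\qquad 1\le|\alpha|\le n .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $L|h|\le1$. Let $\gamma(y)=e^{-|y|^2/(4\sigma^2)}$. If $g=\gamma p$ with $\deg p\le n$, the ladder relations for Hermite functions give
\begin{equation}\label{ladder}
\|\nabla^kg\|_2\le C\lambda^{-k}\|g\|_2\quad(k\le3),\qquad \big\||y|g\big\|_2\le Cn\lambda\|g\|_2 .
\end{equation}
Sobolev's inequality then gives $\|g\|_\infty\le C\lambda^{-3/2}\|g\|_2$. For $C_*$ large, at least half of $\|g\|_2^2$ is carried by $Q/4$.

Tile space by cubes of side $d=|\log\eps|$. Let $\mathcal A$ be the event that $Q$ contains at most $|Q|$ points and every cube meeting $Q/4$ is occupied. Then $\PP(\mathcal A)\ge1-\eps$. Fix a smooth cutoff $0\le\zeta\le1$, supported in $Q$ and equal to $1$ on $Q/2$, with $|\nabla\zeta|\le C/(n\lambda)$.

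Consider any configuration obtained from one in $\mathcal A$ by displacements at most $1$. By Sobolev's inequality on slightly enlarged cubes and \eqref{ladder}, the squared oscillations of $g$ on these cubes have sum at most $Cd^{-3}(d/\lambda)^2\|g\|_2^2$. Since $d/\lambda\to0$, it follows that
\[
\sum_i\zeta(y_i)g(y_i)^2\ge cd^{-3}\|g\|_2^2 .
\]
Apply this to the components of $\gamma\nabla p$, where $p=\sum a_\alpha p_\alpha$. Because $\|\gamma\nabla p\|_2^2=(2\pi)^{3/2}\sigma\sum|\alpha|a_\alpha^2$, the matrix
\[
\Gamma_{\alpha\mu}=\sum_i(\zeta\gamma^2\nabla p_\alpha\cdot\nabla p_\mu)(y_i)
\]
satisfies $\Gamma\ge c\sigma d^{-3}I$.

Move the points for unit time along the vector field
\[
\xi_i=(\zeta\gamma^2)(y_i)\sum_\alpha(\Gamma^{-1}h)_\alpha\nabla p_\alpha(y_i).
\]
Along this motion, $\sum_ip_\alpha(y_i)$ has derivative $h_\alpha$. Up to factors $(nd)^C$, we have on $Q$
\[
\gamma|\nabla^kp_\alpha|\le\sigma^{-k}\ \ (k=1,2),\qquad
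|\nabla(\zeta\gamma^2)|\le\sigma^{-1}\gamma^2,\qquad
\|\Gamma^{-1}\|\le\sigma^{-1},\qquad
\|\nabla_{y_i}\Gamma\|\le\sigma^{-3},
\]
and there are at most $\sigma^3$ points. With the same convention, $|\xi_i|\le\sigma^{-2}|h|$ and $|\nabla_{y_i}\xi_i|\le\sigma^{-3}|h|$. Hence $|\xi_i|\le L|h|$ and $|\operatorname{div}\xi|\le L|h|$ if $C_*$ is large.

The motion starting from $\mathcal A$ therefore exists up to time $1$. Its time-one map is injective, and its Jacobian is at least $e^{-L|h|}$. Given their number, the points are independent and uniform in $Q$. Restrict their law to $\mathcal A$, multiply it by $e^{-L|h|}$, and push it forward to the graph of the map. Both marginals of this measure are dominated by the uniform law, so it extends to the required coupling.
\end{proof}

We now apply the lemma at six scales.

\begin{proof}[Proof of Theorem \ref{screening}]
Write $\omega^0$ as the union of independent Poisson processes $\pi_1,\dots,\pi_6$ of intensity $1/6$. Let $n_1$ be a large constant depending on $s$, and put
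\[
n_j=\lceil\eps^{-(j-1)/3}\rceil\quad(2\le j\le6),\qquad
\lambda_j=\iota^{-j-1},\qquad \rho_j=C_*n_j\lambda_j .
\]
Let $y_0$ be uniform in $B(0,\iota^{-1})$ and independent of $\omega^0$, and set $\nu_0=\delta_{y_0}-\delta_0$.

For $j=1,\dots,6$, condition on the preceding steps and apply Lemma \ref{moments} to $\pi_j$, with parameters $n_j,\lambda_j$ and with $h^{(j)}_\alpha=-\int p_\alpha\,d\nu_{j-1}$. After a failed step we take $h^{(j)}=0$. Put $\nu_j=\nu_{j-1}+\pi_j'-\pi_j$, regarding configurations as counting measures. If the first $j$ steps succeed, then $\nu_j$ is supported in $B(0,\rho_j)$, has total variation at most $\eps^{-6}$, and annihilates all polynomials of degree at most $n_j$.

By \eqref{taylor}, $|h^{(1)}|\lesssim\iota$. For $j\ge1$, we subtract from $p_\alpha$ its Taylor polynomial of degree $n_j$ and obtain
\[
|h^{(j+1)}_\alpha|\le\eps^{-6}\sum_{k>n_j}\frac{(2\rho_j/\lambda_{j+1})^k}{k!}\le\eps^{-6}(C\iota)^{n_j}.
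\]
Thus the displacements at step $j+1$ are at most
\begin{equation}\label{displacement}
\eps^{-C}\iota^{n_j/2},
\end{equation}
where $C$ does not depend on $n_1$. For large $n_1$ this is less than $\eps^{20}$, and the probability that some step fails is at most $\iota|\log\eps|^C$.

The conditional law of each $\pi_j'$ is Poisson, so $y_0,\pi_1',\dots,\pi_6'$ are independent. The law of their union has density $\#(\omega\cap B)/|B|$ with respect to the Poisson law, where $B=B(0,\iota^{-1})$. The union can therefore be made equal to a Poisson process $\omega^-$ outside an event of probability $O(\iota^{3/2})$. The total failure probability is less than $\iota^{1/2}$. Property (a) follows by deleting $0$, $y_0$ and the points moved in the first step.

For (b), put $R_j=n_j\lambda_j/\iota$, so that $R_1\le\ell$. Let $j\le6$ be the largest index with $R_j\le|x|$. The function $y\mapsto F(x-y)$ is holomorphic and bounded by a constant on the complex ball $|y|\le|x|/10$. By Taylor's formula, the field of $\nu_j$ at $x$ is at most $C\eps^{-6}(C\iota)^{n_j}$. The later steps move at most $\eps^{-6}$ points, by at most \eqref{displacement}, and these points stay at distance at least $\eps^2/2$ from $x$. Consequently,
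\[
|F_{\omega^+}(x)-F_{\omega^-}(x)|\le\eps^{-C}\iota^{n_j/2}\le\eps^{20}e^{-n_j}
\]
if $n_1$ is large. When $j<6$, we have $|x|<R_{j+1}\lesssim n_j\eps^{-1/3}\iota^{-8}$, and hence $\eps^{2/5}|x|\le n_j$. When $j=6$, we have $n_6\ge\eps^{-8/5}$. This proves \eqref{decay}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We fix the parameters
\[
c_0=\min\Big\{\frac{s-2}8,\frac1{400}\Big\},\quad
R=\eps^{-c_0/(10s)},\quad r=\eps R,\quad
u_0=10\ell,\quad u_1=R^{-s}\eps^{-2}.
\]
We assume $1\le T\le R$ and write $t_*=\eps^{-2}T$. Define
\begin{gather*}
m_\omega(x)=\sum_{y\in\omega}|F(x-y)|,\qquad
\kappa_\omega(x)^2=\eps+\sum_{y\in\omega}\frac{\eps^s}{|x-y|^{s+2}},\\
\Lambda_\omega(x)=\kappa_\omega(x)+\frac1{\kappa_\omega(x)^2}\sum_{y\in\omega}\frac{\eps^s}{|x-y|^{s+3}} .
\end{gather*}
A state $(x,v)$ is \emph{admissible} if $|v|\le4$ and $\dist(x,\omega)\ge\eps/4$. A trajectory is \emph{regular} on $[0,t]$ if it is admissible there and
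\[
\int_0^t|\dot V_u|\,du\le2R^{2s},\qquad \int_0^t\Lambda_\omega(X_u)\,du\le\eps^{-25/16}.
\]
It is \emph{strongly regular} if the same holds with $4$, $\eps/4$, $2R^{2s}$, $\eps^{-25/16}$ replaced by $3$, $\eps/3$, $R^{2s}$, $\eps^{-31/20}$, respectively.

Our first lemma collects the consequences of Liouville's theorem.

\begin{lemma}\label{apriori}
Almost surely, \eqref{newton} defines a global volume-preserving flow on $(\R^3\setminus\omega)\times\R^3$, and this remains true after adding a point to $\omega$. For the solutions starting from $(0,v)$, every $t\in\R$ and every measurable $H\ge0$,
\begin{equation}\label{liouville}
\E\int H(\omega-X_t,V_t)\,dv=\E\int H(\omega,v)\,dv .
\end{equation}
For initial data satisfying Assumption \ref{data}, let $J_t$ be the indicator that $(X_t,V_t)$ is admissible. Then
\begin{equation}\label{means}
\begin{gathered}
\E J_tm_\omega(X_t)\lesssim\eps^2,\qquad
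\E J_t\Lambda_\omega(X_t)\lesssim\eps^{1/2},\qquad
\E J_t\,\#(\omega\cap B(X_t,\rho))\lesssim\rho^3,\\
\E J_t\sum_{y\in\omega,\ |X_t-y|\ge\rho}|F(X_t-y)|\lesssim\eps^2(\rho/\eps)^{2-s}.
\end{gathered}
\end{equation}
The trajectory is strongly regular on $[0,t_*]$ with probability $1-O(R^{-s})$, and
\begin{equation}\label{speed}
\E\min\big\{\big||V_t|-|V_0|\big|,1\big\}\lesssim\eps^{c_0},\qquad 0\le t\le t_* .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E_t=|V_t|^2+2\sum_y(U(X_t-y)-\eps^{s/2})_+$. Then
\begin{equation}\label{energy}
\Big|\frac d{dt}\sqrt{\mathcal E_t}\Big|\le\sum_{|X_t-y|\ge\sqrt\eps}|F(X_t-y)| .
\end{equation}
Almost surely, the number of points in a unit ball grows at most logarithmically with its distance from the origin. The right side is therefore at most $C_{\omega,\eps}\log(2+|X_t|)$. This excludes both escape to infinity and arrival at a scatterer in finite time. The flow preserves volume because its vector field has zero divergence.

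Let $Q_i$, $i\in\mathbb Z^3$, be the unit cubes, and put
\[
M_{ij}=\E\int_{Q_i\times\R^3}\mathbf 1_{Q_j}(X_t)H(\omega-X_t,V_t)\,dX_0\,dV_0 .
\]
Translation invariance gives $\sum_jM_{0j}=\sum_iM_{i0}$. The first sum is the left side of \eqref{liouville}. By volume preservation, the second is its right side.

By \eqref{liouville} and Assumption \ref{data}, it suffices to prove \eqref{means} for Poisson sums over $|y|\ge\eps/4$, evaluated at the origin. Direct integration gives the three bounds not involving $\Lambda$, and also $\E\kappa^2\lesssim\eps$. The second term of $\Lambda$ has mean at most
\[
\int\min\{|y|^{-1},\eps^{s-1}|y|^{-s-3}\}\,dy\lesssim\eps^{2(s-1)/(s+2)}\le\eps^{1/2}.
\]

With probability $1-O(\eps^{3/2})$ we have $\dist(X_0,\omega)\ge\sqrt\eps$, so that $\mathcal E_0=|V_0|^2$. Integrate \eqref{energy} until time $t_*$ or until admissibility first fails. The integral has mean $O(T\eps^{(s-2)/2})=O(\eps^{3c_0})$. With probability $1-O(\eps^{c_0})$, therefore, $\sqrt{\mathcal E_t}$ stays within $\eps^{c_0}$ of $|V_0|$. This forces $|V_t|\le3$ and $\dist(X_t,\omega)\ge\eps/3$, so admissibility persists up to $t_*$.

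The two integral conditions of strong regularity follow from \eqref{means} and Markov's inequality. Finally, $\mathcal E_t=|V_t|^2$ unless a scatterer lies within $\sqrt\eps$ of $X_t$. This gives \eqref{speed}.
\end{proof}

We next compare trajectories in the coupled configurations of Theorem \ref{screening}. Introduce the incoming shell
\[
\cS=\{(x,v):\ r\le|x|\le2r,\ \ x\cdot v\le0,\ \ 1/2\le|v|\le3\},
\]
whose volume is $O(r^3)$. From a state in $\cS$, draw two backward orbits of duration $u_0$: the free orbit, and the orbit with a single scatterer at the origin. The state is \emph{clear} if
\[
m_{\omega^0}+m_{\omega^-}\le\eps^{19/10}
\]
within distance $1/\ell$ of both curves.

The $b$-neighborhood of these deterministic curves has volume $O(\ell b^2+b^3)$. It contains a scatterer for $b=2/\ell$ with probability $O(1/\ell)$. The remaining scatterers contribute $O((\eps\ell)^s)=O(\eps^{49/25})$ to the mean of the supremum of $m_{\omega^0}+m_{\omega^-}$. Hence every fixed state of $\cS$ is clear with probability $1-O(\eps^{1/50})$.

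\begin{lemma}\label{transfer}
Suppose that $\omega^+,\omega^-$ are screened, and let $\omega,\tilde\omega$ be these configurations in either order. Let $X$ and $\tilde X$ be trajectories in $\omega$ and $\tilde\omega$.
\begin{itemize}
\item[(i)] Suppose that they have the same state at time $0$, and let $t_1\le\eps^{-3}$. Assume that for all $t\in[0,t_1]$ the state $(X_t,V_t)$ is admissible and
\begin{equation}\label{hypothesis}
|X_t|\ge2\ell,\qquad \int_t^{t_1}\Lambda_\omega(X_u)\,du\le\eps^{5/12}\min\{|X_t|,\eps^{-2}\}.
\end{equation}
Then, on this interval,
\begin{gather*}
|\tilde X-X|+|\tilde V-V|\le\eps^{15},\qquad \Lambda_{\tilde\omega}(\tilde X)\lesssim\Lambda_\omega(X),\\
\dist(\tilde X,\tilde\omega)\ge\min\{\dist(X,\omega)-\eps^{14},1\}.
\end{gather*}
\item[(ii)] Suppose that $(X_t,V_t)\in\cS$ is clear. Then $V$ has total variation $O(R^{-s})$ on $[t-u_0,t]$. If the two states at time $t-u_0$ differ by at most $\eps^{15}$, the same is true of $\tilde V$, and on this interval
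\begin{gather}
r^{-1}|\tilde X-X|+|\tilde V-V|\lesssim R^{-s},\qquad
|\tilde X\times\tilde V-X\times V|\le\eps^{3/2},\label{close}\\
\dist(\tilde X,\tilde\omega)\ge\eps,\qquad \Lambda_{\tilde\omega}(\tilde X)\lesssim\eps^{-1}.\notag
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $N^2=\kappa_\omega(X)^2|\tilde X-X|^2+|\tilde V-V|^2$. As long as $|\tilde X-X|\le\eps/8$, we have
\[
|F_\omega(\tilde X)-F_\omega(X)|\lesssim\kappa_\omega(X)^2|\tilde X-X| .
\]
Since also $|\nabla\kappa_\omega|/\kappa_\omega\lesssim\Lambda_\omega$, it follows that
\[
\dot N\le C\Lambda_\omega(X)N+|F_{\tilde\omega}(\tilde X)-F_\omega(\tilde X)| .
\]
Because $5/12>2/5$, the decay in \eqref{decay} absorbs the Gronwall factor allowed by \eqref{hypothesis}. Thus $N\le\eps^{20}t_1\le\eps^{17}$. As $\kappa_\omega\ge\eps^{1/2}$, this gives the first estimate and closes the continuity argument.

The other two estimates follow from property (a). Matched scatterers make comparable contributions to the sums defining $\kappa$ and $\Lambda$. The unmatched ones are at distance at least $\ell/2$ and contribute $O(\eps^s)$ to each sum.

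(ii) Write $u\in[0,u_0]$ for the time measured backward from $t$. Let $X^\circ(u)$ be the backward orbit with one scatterer if $\omega=\omega^+$, and the free orbit otherwise. Repulsion and the condition $x\cdot v\le0$ give $|X^\circ(u)|^2\ge r^2+u^2/4$.

Within distance $cr$ of this curve, the force from the origin has derivative $O(\eps^s(r+u)^{-s-2})$, and all other forces total at most $\eps^{19/10}$. Moreover,
\[
\int_0^{u_0}u\,\eps^s(r+u)^{-s-2}\,du\lesssim R^{-s}\ll1 .
\]
A continuity argument, backward from $t$, shows that the velocities of $X$ and $X^\circ$ differ by at most $2\eps^{19/10}u_0$. Their positions therefore differ by at most $2\eps^{19/10}u_0^2\ll r$.

As long as $|\tilde X-X|\le cr$, both trajectories now have acceleration at most $C\eps^s(r+u)^{-s-1}+\eps^{19/10}$. The integral of this function is $O(R^{-s})$, and its integral against $u$ is $O(rR^{-s})$. Integrating forward from $t-u_0$ proves the variation bounds and the first estimate in \eqref{close}.

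The force from the origin is central, so each angular momentum changes by $O(u_0^2\eps^{19/10})$. This proves the second estimate in \eqref{close}. The last two bounds follow from clearness and $|\tilde X|\gtrsim r$.
\end{proof}

To verify \eqref{hypothesis}, we must control the recent past of a particle that is about to meet a scatterer. Call $(x,v)\in\cS$ \emph{calm} for $\omega$ if its backward trajectory satisfies
\[
|V_{-u}-v|\le\frac1{10},\qquad \dist(X_{-u},\omega)\ge\frac\eps4,\qquad
\int_{u_0}^u\Lambda_\omega(X_{-u'})\,du'\le\eps^{13/30}u
\]
for all $u\in[u_0,u_1]$. Call it \emph{strongly calm} if this holds with the right sides $1/20$, $\eps/3$ and $\eps^{9/20}u$.

For a clear and calm state, projection onto $v$ gives $|X_{-u}|\ge2u/5$. Its backward trajectory therefore satisfies the hypotheses of Lemma \ref{transfer}(i) on $[-u_1,-u_0]$.

\begin{lemma}\label{calm}
The set of states in $\cS$ that are not strongly calm for $\omega^-$ has expected volume $O(R^{-s}r^3)$. The same bound holds for the set of states that are not calm for $\omega^+$.
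\end{lemma}

\begin{proof}
For $\omega^-$, translation invariance lets us start from $(0,v)$ and integrate over $1/2\le|v|\le3$. By \eqref{liouville}, the estimates \eqref{means} apply backward in time. We may discard the event, of measure $O(\eps^3)$, that a scatterer lies within $\eps$ of the starting point.

Before the velocity changes by $1/20$, or the distance to a scatterer falls to $\eps/3$, the trajectory is admissible. Either event forces the time integral of $m_{\omega^-}$ to exceed a positive constant. Their occurrence within time $u_1$ therefore has measure $O(\eps^2u_1)=O(R^{-s})$. Markov's inequality at dyadic values of $u$ shows that the condition on $\Lambda$ fails on a further set of measure $O(\eps^{1/20}|\log\eps|)$. This proves the first assertion.

For the second, let $\cS'$ consist of the states that remain in $\cS$ under all changes of position by $CrR^{-s}$ and of velocity by $CR^{-s}$. Then $|\cS\setminus\cS'|\lesssim R^{-s}r^3$. Follow a state backward for time $u_1$ in $\omega^-$, and then forward for time $u_1$ in $\omega^+$. This map is injective and preserves volume.

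When the pair is screened, Lemma \ref{transfer} shows that the map sends every clear, strongly calm state of $\cS'$ to a state of $\cS$ that is calm for $\omega^+$. The calm states thus have expected volume at least $|\cS|-O(R^{-s}r^3)$.
\end{proof}

We now specify the test functions. Choose $\Delta\in[R^{-4s},2R^{-4s}]$ such that $M=T/\Delta$ is an integer, and put
\[
t_k=k\Delta\eps^{-2},\qquad \vartheta=R^{-\min\{s-2,1\}},\qquad \alpha=\vartheta^{1/2}.
\]
Let $z,z'$ be independent with density $f_0$, and let $\X,\X'$ be their trajectories in the same configuration. The second trajectory will serve to estimate a second moment in $\omega$. Let $I_t$ be the indicator that $X$ is regular on $[0,t]$ and $X'$ is regular on $[0,t_*]$. Put $\tau=\int_0^{t_*}I_t\,dt$. By Lemma \ref{apriori}, $\PP(\tau<t_*)\lesssim R^{-s}$.

A sequence $v_0,\dots,v_M$ defines a polygonal path with vertices $p_j=\X(0)+\Delta\sum_{i<j}v_i$ at times $j\Delta$. Define
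\[
\sep_k=\min\Big\{\min_{0\le i<j\le k}\frac{|p_j-p_i|}{(j-i)\Delta},\ \ \min_{j\le k,\ 0\le t\le T}|p_j-\X'(t)|\Big\}.
\]
For $K\ge1$, a \emph{test function at step $k$} is a measurable function $\varphi_k(z,z',\X',v_0,\dots,v_k;v)$ with the following properties.
\begin{itemize}
\item It is bounded by $K$ and is $K$-Lipschitz in $(\X',v_0,\dots,v_k,v)$ for the maximum of the uniform norms.
\item It vanishes unless $1/2\le|v|\le3$ and $\sep_k\ge\alpha$.
\end{itemize}
We write $\varphi_k(v)$ for its value at $v_j=V_{t_j}$, $j\le k$.

Let $\chi$ be a smooth, radially nonincreasing function, equal to $1$ on $B(0,r)$ and to $0$ outside $B(0,2r)$, with $|\nabla^j\chi|\lesssim r^{-j}$ for $j=1,2$. Writing $x_\perp$ for the projection of $x$ onto $v^\perp$, set
\[
g_k(x,v)=\big[\varphi_k(S(v,x_\perp/\eps))-\varphi_k(v)\big]\,(v\cdot\nabla\chi(x))_+ .
\]
This function is supported in $\cS$ and is $O(K/r)$. The following lemma is the central estimate. It says that incoming scatterers behave as if they were independent of the past.

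\begin{lemma}\label{replacement}
If $t_k\le t\le t_{k+1}$ and $t\ge u_1$, then
\[
\Big|\E\,I_t\Big[\sum_{y\in\omega}g_k(X_t-y,V_t)-\int g_k(x,V_t)\,dx\Big]\Big|\lesssim KR^{-s}r^2 .
\]
\end{lemma}

\begin{proof}
We use Mecke's formula $\E\sum_{y\in\omega}h(y,\omega)=\int\E\,h(y,\omega\cup\{y\})\,dy$; see \cite[Theorem 4.1]{LP}. Take the coupling of Theorem \ref{screening}, independent of $z,z'$. Superscripts $\pm$ will denote quantities computed in the configuration $y+\omega^\pm$ with these initial states. Put
\[
Z^\pm=(X_t^\pm-y,V_t^\pm),\qquad H^\pm=I_t^\pm g_k^\pm(Z^\pm),\qquad \mathbb Q=dy\otimes\PP .
\]
The expression to be estimated is $|\int(H^+-H^-)\,d\mathbb Q|$.

Under $\mathbb Q$, and given the pair $\omega^\pm$, the distribution of $(X_0-y,V_0)$ is bounded by a constant times Lebesgue measure. By volume preservation, so is that of each $Z^\pm$. In particular, $\mathbb Q(Z^\pm\in\cS)\lesssim r^3$. We discard the following three sets.
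\begin{itemize}
\item[(1)] $Z^+\in\cS$, and the pair is not screened, or $Z^+$ is not both clear and calm for $\omega^+$.
\item[(2)] $Z^-\in\cS$, and the pair is not screened, or $Z^-$ is not both clear and strongly calm for $\omega^-$.
\item[(3)] $Z^-\in\cS$, and one of the two trajectories in $y+\omega^-$ is not strongly regular on $[0,t_*]$.
\end{itemize}
The first two have measure $O(R^{-s}r^3)$, by Theorem \ref{screening}, the estimate for clear states and Lemma \ref{calm}. For the third, $y+\omega^-$ has the law of $\omega$ for each $y$. We may replace it by $\omega$, integrate first in $y$, and apply Lemma \ref{apriori} to get the same bound. The discarded sets therefore contribute $O(KR^{-s}r^2)$.

Outside these sets, suppose that one of $H^+,H^-$ is nonzero, and consider the trajectories with that sign. Regularity gives
\[
|p_j-\X(j\Delta)|\le2\Delta R^{2s}\lesssim R^{-2s},\qquad j\le k .
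\]
Since $\sep_k\ge\alpha\ge R^{-1/2}$, it follows that
\[
|X_u-y|\ge R^{-s-1}\eps^{-2}\quad(0\le u\le t-u_1),\qquad
|X'_u-y|\ge R^{-s-1}\eps^{-2}\quad(0\le u\le t_*).
\]
We also have $\eps^{-25/16}\le\eps^{5/12}R^{-s-1}\eps^{-2}$. After translation by $-y$, condition \eqref{hypothesis} thus holds for $X'$ with $t_1=t_*$. It holds for $X$ with $t_1=t-u_0$, by these bounds before time $t-u_1$ and by calmness afterward. Both parts of Lemma \ref{transfer} apply.

The arguments of the two test functions consequently differ by $O(R^{-s})$. The impact vectors $\beta=x_\perp/\eps=v\times(x\times v)/(\eps|v|^2)$ satisfy, by \eqref{close},
\[
|\beta^+-\beta^-|\lesssim R^{-s}(1+|\beta^+|).
\]
Using \eqref{Slip} and \eqref{close} again, we obtain
\[
|g_k^+(Z^+)-g_k^-(Z^-)|\lesssim KR^{-s}/r .
\]
If $g_k^-(Z^-)=0$, this bounds $|H^+-H^-|$. Otherwise $Z^-\in\cS$, so the trajectories with the minus sign are strongly regular, by the exclusion of (3). Then $H^-\ne0$, and Lemma \ref{transfer} applies starting from that sign. It shows that the trajectories with the plus sign are regular. For the variation bound, note that on the intervals covered by part (i) the accelerations differ by $O(\eps^{20}+\eps^{15}\kappa^2)$, and $\int\kappa^2\,du\lesssim\eps^{-C}$ with $C=5$. Indeed, $\int\kappa\,du\le\eps^{-2}$ and $|d\log\kappa/du|\lesssim\eps^{-1}$ imply $\kappa\lesssim\eps^{-3}$. Thus $I_t^+=I_t^-=1$.

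In either case $|H^+-H^-|\lesssim KR^{-s}/r$. Integrating over a set of measure $O(r^3)$ completes the proof.
\end{proof}

A corrector now turns this estimate into an approximate Markov property.

\begin{lemma}\label{markov}
If $\varphi_0,\dots,\varphi_{M-1}$ are test functions supported in $2/3\le|v|\le5/2$, then
\[
\sum_{k<M}\Big|\E\,\mathbf 1_{\{t_k<\tau\}}\big[\varphi_k(V_{t_{k+1}})-P_\Delta\varphi_k(V_{t_k})\big]\Big|\lesssim KT\vartheta .
\]
\end{lemma}

\begin{proof}
By mollification, we may take each $\varphi_k$ to be $C^1$ in $v$ and supported in $1/2\le|v|\le3$. Let $v_\infty(x,v)$ be the final velocity of the motion from $(x,v)$ with a single scatterer at the origin. Put
\[
c_k(x,v)=\varphi_k(v_\infty(x,v))-\varphi_k(v).
\]
Since $v_\infty$ is constant along that motion, $(v\cdot\nabla_x+F\cdot\nabla_v)c_k=-F\cdot\nabla\varphi_k$.

We first show that $|\nabla_vc_k|\lesssim KR$ for $|x|\le2r$. It suffices to consider $1/2\le|v_\infty|\le3$. Measure length and time in units of $\eps$. The orbit $q(t)$ satisfies $(|q|^2)''\ge2|v_\infty|^2$, so $|q(t)|\gtrsim1+|t-t^\circ|$ for some $|t^\circ|\lesssim R$. Write a solution of the linearized equation as $\xi=A+(t-t^\circ)B$, with $B=\dot\xi$. Then
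\[
|\dot A|+|\dot B|\lesssim(1+|t-t^\circ|)^{-s}(|A|+|B|).
\]
Gronwall's inequality gives $|\nabla_vv_\infty|\lesssim R$, as required.

Outside $B(0,r)$, the velocity changes by $O(R^{-s})$ on each of the two legs of such an orbit. Conservation of angular momentum and \eqref{Slip} therefore give, for $r\le|x|\le2r$,
\[
v_\infty=\begin{cases}S(v,x_\perp/\eps)+O(R^{-s}),&x\cdot v\le0,\\ v+O(R^{-s}),&x\cdot v\ge0,\end{cases}
\]
at all speeds relevant to $c_k$ and $g_k$. Hence
\begin{equation}\label{flux}
|c_k\,v\cdot\nabla\chi-g_k|\lesssim KR^{-s}r^{-1}\mathbf 1_{\{|x|\le2r\}}.
\end{equation}
Integration along lines parallel to $v$ also gives
\begin{equation}\label{average}
\begin{aligned}
\int g_k(x,v)\,dx
&=\eps^2|v|\int_{v^\perp}\big[\varphi_k(S(v,\beta))-\varphi_k(v)\big]\chi(\eps\beta)\,d\beta\\
&=\eps^2\cL\varphi_k(v)+O(K\eps^2R^{2-s}).
\end{aligned}
\end{equation}

On $[t_k,t_{k+1}]$, consider $\Theta_k(t)=\varphi_k(V_t)+\sum_y(\chi c_k)(X_t-y,V_t)$. Pathwise differentiation gives
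\[
\dot\Theta_k=\sum_y(1-\chi)F\cdot\nabla\varphi_k+\sum_yc_k\,V_t\cdot\nabla\chi+\sum_y\chi\nabla_vc_k\cdot F_{\omega\setminus\{y\}}(X_t),
\]
where the omitted arguments are $(X_t-y,V_t)$. Multiply by $I_t$. The first sum has absolute mean $O(K\eps^2R^{2-s})$ by \eqref{means}. The third has absolute mean $O(KRr^3\eps^2)$, by \eqref{liouville} and two applications of Mecke's formula.

For the second sum we use \eqref{flux}, Lemma \ref{replacement} and \eqref{average}. When $t<u_1$, both terms in Lemma \ref{replacement} have absolute mean $O(Kr^2)$, and $r^2u_1=R^{2-s}$. Summing over the steps gives
\begin{equation}\label{summed}
\sum_k\Big|\E\,\mathbf 1_{\{t_k<\tau\}}\Big[\Theta_k(t_{k+1}\wedge\tau)-\Theta_k(t_k)-\eps^2\int_{t_k}^{t_{k+1}\wedge\tau}\cL\varphi_k(V_t)\,dt\Big]\Big|\lesssim KTR^{2-s}.
\end{equation}

The correctors at the grid times contribute $O(KMr^3)$. There is at most one step with $t_k<\tau<t_{k+1}$, and it exists with probability $O(R^{-s})$. The largest number of scatterers in a unit ball centered within $4t_*$ of $X_0$ has $L^2$ norm $O(|\log\eps|)$. By the Cauchy--Schwarz inequality, this last step contributes $O(KR^{-s/2}|\log\eps|)$. Both errors are $O(KT\vartheta)$.

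Finally, rotation and scaling in \eqref{generator} give
\[
|\cL\varphi_k|\lesssim K,\qquad |\cL\varphi_k(v)-\cL\varphi_k(v')|\lesssim K|v-v'|^{1-2/s},
\]
because $\int_0^\infty\min\{h,\theta(b)\}\,b\,db\lesssim h^{1-2/s}$. Within a step, $\E I_t|V_t-V_{t_k}|\lesssim\Delta$ by \eqref{means}, and the same bound holds for the increments of $W$. Both the integral in \eqref{summed} and $(P_\Delta\varphi_k-\varphi_k)(V_{t_k})$ can thus be replaced by $\Delta\cL\varphi_k(V_{t_k})$, with mean error $O(K\Delta^{2-2/s})$ per complete step. These errors sum to $O(KT\vartheta)$.
\end{proof}

The last ingredient shows that the separation condition is typical for the Boltzmann process.

\begin{lemma}\label{separation}
Let $(Y,W)$ start from $z$ and be independent of $(\omega,z')$. For $v_j=W_{j\Delta}$,
\[
\PP(\sep_M<2\alpha)\lesssim T^3\eta,\qquad \eta=\alpha^{1/(32s+25)} .
\]
\end{lemma}

\begin{proof}
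We may assume $T^3\eta\le1$. Let $\mathcal A$ be the event that the following conditions hold on $[0,T]$.
\begin{itemize}
\item No jump has angle greater than $\pi-\eta$.
\item No two jumps of angle at least $\eta^3$ occur within time $\eta^7$.
\item In every interval of length $\eta^7$, the angles smaller than $\eta^3$ have sum at most $\eta/10$.
\end{itemize}
By \eqref{angle}, the jumps in the first two conditions have rates $O(\eta^2)$ and $O(\eta^{-3})$. On a fixed interval, the sum in the third condition has mean $O(\eta^7)$ and variance $O(\eta^{10})$. Chebyshev's inequality and a union bound give $\PP(\mathcal A^c)\lesssim T\eta$.

On $\mathcal A$, in each interval of length $\eta^7$, the direction of $W$ stays within $\eta/10$ of one of two directions making an angle at most $\pi-\eta$. Its component along their bisector is at least $c\eta$. Thus every chord of duration $u\le\eta^7$, of either $Y$ or its polygon, has length at least $c\eta u$.

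For longer chords, fix $t-t'\ge\eta^7/2$ and divide $[t',t'+\eta^7/2]$ into seven equal intervals. In each of the four odd-numbered intervals, select the first jump with $\eta^{-4}\le|\beta|\le2\eta^{-4}$. All four exist with probability $1-O(e^{-c/\eta})$. On $\mathcal A$, the three displacements between them have lengths $b_1,b_2,b_3\ge c\eta^8$.

By \eqref{angle}, the direction after each selected jump has conditional density $O(\eta^{-8s})$ on the sphere. At the cost of a factor $C\eta^{-32s}$, we may make these four directions independent and uniform. The three displacements then have independent uniform directions, given their lengths and the remaining parts of $Y_t-Y_{t'}$.

The sum of the first two displacements has density at most $(8\pi b_1b_2|x|)^{-1}$. Averaging over the third bounds the density of their total by $(8\pi b_1b_2b_3)^{-1}$. Therefore
\[
\PP(\mathcal A,\ |Y_t-Y_{t'}|\le\rho)\lesssim\rho^3\eta^{-32s-24}+e^{-c/\eta}.
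\]
Take $\rho=C\alpha T$ and sum over pairs of times in a grid of spacing comparable to $\alpha T$. Outside a further event of probability $O(T^3\eta)$, every chord of $Y$ of duration at least $\eta^7$ has length at least $4\alpha T$. The uniform distance between $Y$ and its polygon has mean $O(\Delta T)$, so it exceeds $\alpha$ with probability $O(\Delta T/\alpha)$. This controls the first minimum in $\sep_M$.

For the second minimum, discard the event, of probability $O(R^{-s})$, that $\X'$ has speed greater than $4$. Given $\X'$ and $W$, the starting points for which $Y$ comes within $3\alpha$ of the range of $\X'$ are covered by $O(T^2/\alpha^2)$ balls of radius $O(\alpha)$. By Assumption \ref{data}, this event has probability $O(T^2\alpha)$.
\end{proof}

We can now combine the estimates.

\begin{proof}[Proof of Theorem \ref{main}]
Let $H(z,z',\X',v_0,\dots,v_M)$ be bounded by $K$, be $K$-Lipschitz in $\X'$ and the velocities, and vanish when $\sep_M<\alpha$. We suppress its first three arguments. We claim that
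\begin{equation}\label{comparison}
\big|\E H(V_{t_0},\dots,V_{t_M})-\E H(W_0,W_\Delta,\dots,W_{M\Delta})\big|\lesssim KT\vartheta ,
\end{equation}
with $W$ as in Lemma \ref{separation}.

Let $w=|V_0|$, which is determined by $z$. Choose a Lipschitz function $\psi$ supported in $[2/3,5/2]$ and equal to $1$ on $[1,2]$. Define
\[
H_k(v_0,\dots,v_k)=\psi(|v_k|)\,\E_{\hat W}H\big(v_0,\dots,v_{k-1},\hat W_0,\hat W_\Delta,\dots,\hat W_{(M-k)\Delta}\big),
\]
where $\hat W$ has generator $\cL$ and starts from $wv_k/|v_k|$. Two such processes can be coupled by rotating the entire path. Hence $H_k$ is $CK$-Lipschitz, uniformly in $k$. Since $\sep_M\le\sep_k$, the function $\varphi_k(v)=H_{k+1}(v_0,\dots,v_k,v)$ is a test function at step $k$, with constant $CK$.

If $|v_k|=w$, the Markov property gives $P_\Delta\varphi_k(v_k)=H_k(v_0,\dots,v_k)$. In general, the scaling of the jump rates shows that the two sides differ by $O(K\min\{||v_k|-w|,1\})$. The same bound holds for $H_M-H$, with $k=M$. By \eqref{speed}, these errors have total mean $O(KM\eps^{c_0})=O(KT\vartheta)$.

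Now telescope $H_M-H_0$ along the true velocities. The sum over the steps with $t_k\ge\tau$ itself telescopes, and has absolute mean $O(KR^{-s})$. Lemma \ref{markov} bounds the remaining steps. Since $\E H_0(V_0)$ is the second expectation in \eqref{comparison}, the claim follows.

Put $\bar G(z)=\E\,G(Y^z)$, and let $\mathbf p$ be the polygonal path with vertices $p_j$. Define
\[
\Phi=\min\{1,(\sep_M/\alpha-1)_+\}.
\]
Apply \eqref{comparison}, with $K=CT/\alpha$, to the two functions
\[
\Phi\qquad\text{and}\qquad \Phi\,\big[G(\mathbf p)-\bar G(z)\big]\big[G(\X')-\bar G(z')\big].
\]
The first application and Lemma \ref{separation} show that $\E(1-\Phi)\lesssim T^2\alpha+T^3\eta$ for both sequences of velocities. We may therefore remove $\Phi$ from the second application at this cost.

Replacing the polygons by $\X$ and $Y$ costs $O(R^{-s}+\Delta R^{2s}+\Delta T)$. The variable $G(Y)-\bar G(z)$ has mean zero and is independent of $(\omega,z')$. We conclude that
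\[
\E\big[G(\X)-\bar G(z)\big]\big[G(\X')-\bar G(z')\big]\lesssim T^3\eta .
\]
The left side equals
\[
\E_\omega\Big(\int\big[G(\X^{\omega,z})-\bar G(z)\big]f_0(z)\,dz\Big)^2 .
\]
The number $\eta$ is a positive power of $\eps$ with exponent depending only on $s$. The theorem follows from the Cauchy--Schwarz inequality when $a$ is sufficiently small.
\end{proof}

\subsection{Proof of Theorem \ref{brownian}}

\begin{proof}
The rescaled densities satisfy Assumption \ref{data} with the same $C_0$. Diffusive rescaling of paths is $1$-Lipschitz for $T\ge1$. By Theorem \ref{main}, applied to a countable convergence-determining family of bounded Lipschitz functionals, it suffices to prove the Brownian limit for $Y$.

Fix the speed $w$ and put $\nu=A_sw^{1-4/s}$. From \eqref{generator}, $\cL v=-\nu v$. Therefore
\[
N_t=W_t-W_0+\nu(Y_t-Y_0)
\]
is a martingale with bounded jumps. By rotational symmetry, its predictable quadratic variation has derivative
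\[
\tfrac23\nu w^2I+c(w)\big(W_t\otimes W_t-\tfrac13w^2I\big)
\]
for a constant $c(w)$. The entries of the traceless matrix are eigenfunctions of $\cL$ with the negative eigenvalue
\[
-3\pi w^{1-4/s}\int_0^\infty\sin^2\theta(b)\,b\,db .
\]
Their time averages thus tend to zero in $L^2$.

The martingale functional central limit theorem \cite[Theorem 7.1.4]{EK} states that martingales with uniformly vanishing jumps, whose predictable quadratic variations converge in probability to $t\Sigma$, converge to Brownian motion with covariance $\Sigma$. Apply it to $T^{-1/2}N_{Tt}$. Since $W$ is bounded, $T^{-1/2}(Y_{Tt}-Y_0)$ converges to Brownian motion with covariance $2w^2I/(3\nu)=2D(w)I$. Integration against $g_0$ completes the proof.
\end{proof}

\section{Conclusion and discussions}\label{conclusion}

We have derived Brownian motion from Newton's law in a typical Poisson field of untruncated repulsive inverse power potentials in three dimensions. The result covers every exponent for which the force converges absolutely, and it holds over polynomially many mean free times.

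The exponent $a$ is small and has not been optimized; our time range is shorter than the one obtained for hard spheres in \cite{LT}. For $s\le2$, including the Coulomb case, distant scatterers must be controlled through cancellations, which the estimates above do not provide. Analyticity of the potential is used in Theorem \ref{screening}, so merely smooth tails would need another argument. We do not address the limit of infinite time at fixed $\eps$.

\end{document}
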